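\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\vecx}{\mathbf{x}}
\newcommand{\vecy}{\mathbf{y}}
\newcommand{\vecb}{\mathbf{b}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\frk}{\mathsf{frk}}
\newcommand{\ESym}{\mathrm{ESym}}
\newcommand{\IMM}{\mathrm{IMM}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\poly}{\operatorname{poly}}

\title{Sublogarithmic-depth homogeneous formula lower bounds\\ via the Frobenius map}
\author{Claude}
\date{Autonomous unpublished manuscript}

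\begin{document}
\maketitle

\begin{abstract}
Over any field of characteristic $p>0$, we show that a homogeneous formula of product-depth $\Delta$ computing the elementary symmetric polynomial of degree $d$ in $n\ge d^2$ variables has size at least $\frac1{3d}\exp(\Delta(d^{1/\Delta}-1)/p)$. The same holds for iterated matrix multiplication. For fixed $p$ and $d=n^{\Omega(1)}$, this is superpolynomial at \emph{every} depth $o(\log n)$, while depth $O(\log n)$ already captures all homogeneous formulas of polynomial size. Over fields other than $\F_2$, the superpolynomial bounds in the literature stop at depth $O(\log\log\log n)$.

For a family of read-once formulas we get matching bounds of $2^{\Theta(\Delta d^{1/\Delta})}$, so the reduction of homogeneous formulas to logarithmic depth is optimal. We also prove exponential lower bounds for non-homogeneous constant-depth circuits of formal degree up to $d^{2-\epsilon}$, and here the exponent $2$ is sharp. All the proofs use one measure, the rank of multiplication by a polynomial modulo $x_1^p,\dots,x_n^p$.
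\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

An arithmetic formula builds a polynomial from variables and constants by taking linear combinations and products, without reusing intermediate results. It is \emph{homogeneous} if every intermediate result is a homogeneous polynomial. No explicit polynomial of polynomially bounded degree is known to need homogeneous formulas of superpolynomial size. Finding one is part of the first open problem posed by Amireddy, Garg, Kayal, Saha and Thankey \cite{AGKST}. The problem can be attacked one depth at a time. A homogeneous formula of size $s$ and degree $d$ can be rebalanced to depth $O(\log d)$ and size $\poly(s)$ \cite{FLMST}, so lower bounds at logarithmic depth would settle it.

The known lower bounds are far from this depth. Limaye, Srinivasan and Tavenas \cite{LST21} obtained the first superpolynomial bounds for all constant depths. The direct argument of \cite{AGKST} shows that homogeneous formulas of product-depth $\Delta$ for the product of $d$ matrices of order $n$ have size
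\[
2^{-O(d)}\cdot n^{\Omega(d^{2^{1-\Delta}})}.
\]
This is superpolynomial only if $\Delta=O(\log\log\log n)$. One of the three logarithms comes from the factor $2^{-O(d)}$, which keeps the degree small. The more basic obstacle is the exponent $d^{\exp(-\Theta(\Delta))}$. It becomes constant at $\Delta=O(\log\log d)$, however large $d$ is allowed to be. In contrast, the divide-and-conquer upper bound has exponent $O(\Delta d^{1/\Delta})$. We study two questions.

\medskip
\noindent\textbf{Question 1:} Can a lower bound for homogeneous formulas have exponent $\Omega(\Delta d^{1/\Delta})$?

\medskip
\noindent\textbf{Question 2:} Is there a small depth-$3$ formula whose output is homogeneous, but is hard for homogeneous formulas of every small depth?

\medskip
\noindent\textbf{Motivation for Question 1.} For $d=n^{\Omega(1)}$, such a bound stays superpolynomial for all $\Delta=o(\log n)$, the widest range possible short of solving the full problem. Bounds of this shape are known for multilinear formulas \cite{RY09,CLS19}. The measure of \cite{LST21} faces barriers well before this point \cite{LST22,BDS22}, so a different weakness of homogeneous formulas is needed.

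\medskip
\noindent\textbf{Motivation for Question 2.} Lower bounds for general formulas are often proved by homogenizing first, so one wants to know what this step must cost. The usual test case is the elementary symmetric polynomial $\ESym_{n,d}$. Over a field with more than $n$ elements, Ben-Or's interpolation formula computes it in depth $3$ and size $O(n^2)$ (see \cite{SW01}). Nisan and Wigderson \cite{NW97} showed that it is hard for homogeneous formulas of depth $3$. Hrube\v{s} and Yehudayoff \cite{HY11} handled larger depths under the additional assumption of multilinearity.

\subsection{Our Results}

We answer both questions positively in every fixed positive characteristic (for Question~2, over fields large enough for Ben-Or's formula). Throughout, $\F$ is an arbitrary field, finite or infinite, of characteristic $p>0$. The theorems show their dependence on $p$ explicitly. In asymptotic remarks, $p$ is a constant.

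\begin{theorem}[\textbf{Lower bound for homogeneous formulas}]\label{thm:main}
Let $d,\Delta\ge1$ and $n\ge d^2$. Every homogeneous formula over $\F$ of product-depth at most $\Delta$ that computes $\ESym_{n,d}$, or the iterated matrix multiplication polynomial $\IMM_{n,d}$, has size at least
\[
\frac1{3d}\cdot\exp\left(\frac{\Delta\,(d^{1/\Delta}-1)}{p}\right).
\]
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item If $\Delta=\epsilon\log d$, then $\Delta(d^{1/\Delta}-1)=\epsilon(2^{1/\epsilon}-1)\log d$. Hence the bound is $d^{\omega(1)}$ whenever $\Delta=o(\log d)$.
\item For $\Delta\le\log d$, divide and conquer gives both polynomials homogeneous formulas of size $n^{O(\Delta d^{1/\Delta})}$. The exponent is therefore optimal up to a factor $O(\log n)$.
\item Take $n=d^2$ and $|\F|>n$. Ben-Or's formula has size $O(n^2)$ and depth $3$. Homogenizing it costs $2^{n^{\Omega(1)}}$ at any constant depth, and $n^{\omega(1)}$ at any depth $o(\log n)$.
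\item The proof uses less than homogeneity. It works for all formulas whose leaves are variables, with arbitrary constants on the wires.
\end{enumerate}
\end{remark}

For a family of read-once polynomials $R_{k,h}$, defined in Section~\ref{sec:families}, the factor $\log n$ between the lower and upper bounds disappears.

\begin{theorem}[\textbf{Optimal size-depth tradeoff}]\label{thm:tight}\leavevmode
\begin{enumerate}
\item The polynomial $R_{2,h}$ has degree $d=2^h$ and a homogeneous formula of size $36^h=\poly(d)$. For $1\le\Delta\le h$, the least size $s$ of a homogeneous formula over $\F$ of product-depth at most $\Delta$ computing it satisfies
\[
\tfrac13\exp\left(\Delta d^{1/\Delta}/(2p)\right)\ \le\ s\ \le\ 36^{\,2\Delta d^{1/\Delta}}.
\]
\item For $k\ge2$ and $\Delta\ge1$, the polynomial $R_{k,2\Delta}$ has a homogeneous formula of product-depth $2\Delta$ and size $N=2^{\Theta(k\Delta)}$. Every homogeneous formula over $\F$ of product-depth at most $\Delta$ computing it has size at least $\frac13N^{k/(5p)}$.
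\end{enumerate}
\end{theorem}

By Item 1, no transformation with polynomial blow-up can turn all homogeneous formulas into homogeneous formulas of depth $o(\log d)$. So the depth reduction of \cite{FLMST} is optimal when the degree and the size are polynomially related. That paper proved optimality for monotone formulas. By Item 2, halving the product-depth has a superpolynomial cost throughout the range $\Delta=o(\log N)$.

Our last result concerns circuits that need not be homogeneous. We assume only a bound on their formal degree, that is, the degree computed without regard to cancellations.

\begin{theorem}[\textbf{Lower bound for circuits of subquadratic formal degree}]\label{thm:formal}
Let $1\le d\le n/2$, $\Delta\ge1$ and $m=\min\{d^2,n\}$. Every circuit over $\F$ of product-depth at most $\Delta$ and formal degree at most $D$ that computes $\ESym_{n,d}$ or $\IMM_{n,d}$ has size at least
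\[
\frac1{6p\,m^{3/2}}\cdot\exp\left(\frac{(m/D)^{1/\Delta}}{16p^2}\right).
\]
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item Let $d\ge\sqrt n$. With formal degree at most $n^{1-\epsilon}$, constant-depth circuits for $\ESym_{n,d}$ need size $\exp(\Omega(n^{\epsilon/\Delta}))$. Ben-Or's formula has formal degree $n$. So the threshold is sharp over large fields.
\item Homogeneous circuits may be assumed to have $D=d$. For them, and $n\ge d^2$, the bound is $d^{-O(1)}\exp(\Omega(d^{1/\Delta}))$.
\end{enumerate}
\end{remark}

We do not prove superpolynomial bounds for homogeneous formulas of unrestricted depth, and we prove nothing in characteristic zero. Section~\ref{sec:conclusion} explains why our argument stops at these two points.

\subsection{Techniques and proof overview}

\noindent\textbf{Step 1: A measure that penalizes every factor.}
Let $A_n=\F[\vecx]/(x_1^p,\dots,x_n^p)$, and let $\frk(f)$ be the rank of multiplication by $f$ on $A_n$, divided by $\dim A_n$. This measure is sub-additive. The Frobenius map is additive, so \emph{every} polynomial $Q$ without a constant term satisfies $Q^p=0$ in $A_n$. An operator whose $p$-th power is zero kills at least a $1/p$ fraction of the dimension of any space that it preserves. Applied to the ideal generated by $f$, this gives
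\begin{equation}\label{eq:key}
\frk(Qf)\le(1-1/p)\cdot\frk(f).
\end{equation}
So a product of $t$ non-constant homogeneous polynomials has measure at most $e^{-t/p}$.

The point of \eqref{eq:key} is that the degree of $Q$ plays no role. In \cite{AGKST}, with derivatives of order $k$, a factor of degree $e$ is penalized according to the distance from $ke/d$ to the nearest integer. By Dirichlet's approximation theorem, for every $q$ some degree $e\le q$ makes this distance smaller than $1/q$. Accordingly, their degree thresholds are squared from one layer to the next. Ours are multiplied by $d^{1/\Delta}$.

\medskip
\noindent\textbf{Step 2: Decomposition.}
Products of large fan-in have small measure, and products of small fan-in raise the degree slowly. An induction that balances the two effects writes a shallow formula as a polynomial of degree less than $d$ plus a polynomial of small measure (Lemma~\ref{lem:decomp}).

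\medskip
\noindent\textbf{Step 3: Explicit polynomials of large measure.}
Modulo the squares of the variables, multiplication by $\ESym_{n,d}$ is a direct sum of set-inclusion matrices. These have large rank in every characteristic \cite{Wil90,Fra90}, which yields $\frk(\ESym_{n,d})\ge1/(3d)$. Adding terms of lower degree cannot decrease the measure, so Step 2 forces the formula to be large.

\medskip
\noindent\textbf{Beyond homogeneity.}
A factor with a non-zero constant term is invertible in $A_n$, and \eqref{eq:key} fails for it. Here we use a second consequence of the Frobenius map: substituting arbitrary polynomials without constant terms for the variables never increases the measure (Lemma~\ref{lem:subst}). So the inputs of a product gate may be treated as independent variables. The counting argument behind the cap set bound \cite{CLP17,EG17} then shows that a product of factors of degrees $a_1,\dots,a_t$ is close in measure to a polynomial of degree roughly $(\sum_ja_j^2)^{1/2}$. A shallow circuit of formal degree $D$ is therefore close to a polynomial of degree roughly $\sqrt D$.

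\subsection{Prior Work}

\noindent\textbf{Homogeneous and low-depth circuits.}
Exponential lower bounds are known for homogeneous circuits of depth $3$ \cite{NW97} and depth $4$ \cite{KLSS17,KS17}. At depth $5$ they are known over fixed finite fields \cite{KS19,ABT26}, and a recent preprint \cite{OAI26} proves an $n^{\Omega(\sqrt n)}$ bound for $\IMM_{n,n}$ in characteristic zero. For larger depths, the bounds of \cite{LST21} were sharpened in \cite{BDS22,AGKST} and extended to non-homogeneous circuits over all fields by Forbes \cite{For24}. These all have exponent $d^{\exp(-\Theta(\Delta))}$. Superpolynomial bounds at unrestricted depth are known for \emph{weighted} homogeneous formulas, in which different variables have different degrees \cite{FLST24}.

\medskip
\noindent\textbf{Multilinear formulas.}
The closest statements to Theorem~\ref{thm:main} assume multilinearity. They are the $2^{n^{\Omega(1/\Delta)}}$ bound of \cite{RY09}, the $2^{\Omega(d^{1/\Delta})}n$ bound of \cite{HY11} for homogeneous multilinear formulas computing $\ESym_{n,d}$, and the $2^{\Omega(\Delta d^{1/\Delta})}$ bound of \cite{CLS19} for $\IMM_{2,d}$. The plan of charging a fixed loss to each factor of a product comes from this line of work. There the loss relies on the factors having disjoint sets of variables.

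\medskip
\noindent\textbf{Boolean circuits.}
Steps 2 and 3 are modelled on the approximation method of Razborov and Smolensky \cite{Raz87,Smo87}, with a rank in place of the fraction of inputs on which an error occurs. Over $\F_2$, an arithmetic formula is a Boolean formula with AND and parity gates. For that one field, their method and its formula version \cite{RS19} already give superpolynomial bounds at depth $o(\log n)$, without assuming homogeneity. Arguing with evaluations breaks down over $\F_3$ and $\F_4$, where a product of non-zero values can count modulo a second prime. Our bounds do not depend on the size of the field.

\medskip
\noindent\textbf{The measure.}
The quantity $\frk(f)$ is familiar in commutative algebra. The number $p^n(1-\frk(f))$ is the first value of the Hilbert--Kunz function of the hypersurface $f=0$ \cite{Mon83}, and $\frk(f)$ is a value of its $F$-signature function \cite{BST13}. Our use of Jordan blocks for sums in disjoint variables follows Han and Monsky \cite{HM93}. For $p=2$, the measure is also a variant of the projected shifted partials of \cite{KLSS17} in which no derivatives are taken. Working modulo a suitable ideal is one of the directions suggested at the end of \cite{AGKST}.

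\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:prelim} defines the measure, the models and the polynomials. Section~\ref{sec:products} analyses a single product. Section~\ref{sec:formulas} proves Theorems~\ref{thm:main} and~\ref{thm:tight}, and Section~\ref{sec:circuits} proves Theorem~\ref{thm:formal}. A few supporting proofs are in the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

We write $[n]=\{1,\dots,n\}$ and $\vecx=(x_1,\dots,x_n)$. For $S\subseteq[n]$, let $x_S=\prod_{i\in S}x_i$. The symbol $\log$ denotes the binary logarithm. The constant term of a polynomial $f$ is $f(\zero)$, and its homogeneous component of degree $k$ is $H_k(f)$. The zero polynomial has degree $-\infty$. We set
\[
\theta:=1-1/p\ \le\ e^{-1/p}.
\]
We use several times that the rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks.

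\subsection{The complexity measure}

The algebra $A_n:=\F[\vecx]/(x_1^p,\dots,x_n^p)$ is graded by degree. The $p^n$ monomials $\vecx^u$ with $u\in\{0,\dots,p-1\}^n$ form a basis of it.

\begin{definition}[\textbf{Frobenius rank}]
For $f\in\F[\vecx]$, let $\frk(f):=p^{-n}\cdot\dim_\F(fA_n)\in[0,1]$.
\end{definition}

Since $A_{n+m}=A_n\otimes A_m$, we have $\frk(fg)=\frk(f)\,\frk(g)$ when $f$ and $g$ use disjoint sets of variables. In particular, adding unused variables does not change the measure. The next proposition is proved in Appendix~\ref{app:prelim}.

\begin{proposition}[\textbf{Basic properties}]\label{prop:basic}
Let $f,g_i,h_i\in\F[x_1,\dots,x_n]$, where $n\ge1$.
\begin{enumerate}
\item If $f=\sum_ih_ig_i$, then $\frk(f)\le\sum_i\frk(g_i)$.
\item If $\deg f\le d$, then $\frk(H_d(f))\le\frk(f)$.
\item For every $k$, we have $\frk(H_k(f))\le pn\cdot\frk(f)$.
\end{enumerate}
\end{proposition}

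\subsection{Algebraic circuits}

A \emph{circuit} is a directed acyclic graph with one output gate. Parallel wires are allowed. Its input gates are labelled by variables or by elements of $\F$. Every other gate is a sum or a product of one or more children. Each wire carries an element of $\F$, which multiplies the value sent along it. A \emph{formula} is a circuit whose graph is a tree. The \emph{size} of a circuit is its number of gates. For formulas we count only the leaves, which makes the lower bounds stronger. The \emph{product-depth} is the largest number of product gates on a path. We use the same letter for a circuit and the polynomial that it computes.

The \emph{formal degree} of a variable is $1$ and that of a constant is $0$. At a sum gate it is the maximum over the incoming wires, and at a product gate it is the sum. The formal degree of a circuit is that of its output gate.

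A circuit is \emph{homogeneous} if each of its gates computes a homogeneous polynomial. We call a circuit \emph{unit-free} if all its input gates are labelled by variables. In a unit-free circuit, every gate computes a polynomial with zero constant term. The following standard fact is also proved in Appendix~\ref{app:prelim}.

\begin{proposition}[\textbf{Normal form}]\label{prop:normal}
Let $C$ be a homogeneous circuit computing a polynomial of degree $d\ge1$. The same polynomial has a unit-free circuit of formal degree $d$ whose size and product-depth are at most those of $C$. If $C$ is a formula, then so is the new circuit.
\end{proposition}

\subsection{Polynomial families}\label{sec:families}

\noindent\textbf{Elementary symmetric polynomials.} Let $\ESym_{n,d}:=\sum_{S\subseteq[n],\,|S|=d}x_S$.

\medskip
\noindent\textbf{Iterated matrix multiplication.} Let $X^{(1)},\dots,X^{(d)}$ be $n\times n$ matrices of distinct variables. Then $\IMM_{n,d}:=(X^{(1)}\cdots X^{(d)})_{1,1}$. For $d\ge2$, the substitution
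\begin{equation}\label{eq:proj}
X^{(1)}_{1,j}\mapsto x_j,\qquad
X^{(r)}_{i,j}\mapsto x_j\quad(1<r<d,\ i<j),\qquad
X^{(d)}_{i,1}\mapsto\sum_{j>i}x_j,
\end{equation}
with all other variables set to $0$, turns $\IMM_{n,d}$ into $\ESym_{n,d}$. For $d=1$ we use $X^{(1)}_{1,1}\mapsto\sum_jx_j$.

\medskip
\noindent\textbf{Read-once polynomials.} Fix $k\ge2$ and put $K=2\cdot3^k$. Let $R_{k,0}$ be a variable, and let
\[
R_{k,h}:=\sum_{i=1}^{K}\prod_{j=1}^kR_{k,h-1}^{(i,j)},
\]
where the $R^{(i,j)}_{k,h-1}$ are copies of $R_{k,h-1}$ on pairwise disjoint sets of variables. This defines a homogeneous formula of degree $k^h$, product-depth $h$ and size $(2k\cdot3^k)^h\le6^{kh}$.

\section{Structure of a product modulo $p$-th powers}\label{sec:products}

The characteristic enters our arguments through one identity. If $Q=\sum_{u\neq0}c_u\vecx^u$ has zero constant term, then
\begin{equation}\label{eq:frob}
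Q^p=\sum_{u\ne0}c_u^p\,\vecx^{pu}=0\quad\text{in }A_n.
\end{equation}

\begin{lemma}[\textbf{Every factor loses a constant fraction}]\label{lem:product}
Let $f,Q_1,\dots,Q_t\in\F[\vecx]$, with $Q_j(\zero)=0$ for all $j$. Then $\frk(Q_1\cdots Q_t\cdot f)\le\theta^t\cdot\frk(f)$.
\end{lemma}

\begin{proof}
It suffices to treat $t=1$. Multiplication by $Q_1$ is a linear map $T$ from $V=fA_n$ to itself, and $T^p=0$ by \eqref{eq:frob}. Hence $\dim V=\dim\ker T^p\le p\cdot\dim\ker T$. It follows that
\[
\dim(Q_1fA_n)=\dim V-\dim\ker T\le\theta\cdot\dim V.\qedhere
\]
\end{proof}

The next lemma says that independent variables give the largest rank among all commuting elements whose $p$-th powers vanish. Its proof is a concrete form of the standard fact that, over a Hopf algebra, the tensor product of any module with a free module is free.

\begin{lemma}[\textbf{Substitution}]\label{lem:subst}
Let $B$ be a finite-dimensional commutative $\F$-algebra, and let $b_1,\dots,b_t\in B$ satisfy $b_j^p=0$. Then for every $g\in\F[y_1,\dots,y_t]$,
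\[
\dim\big(g(\vecb)B\big)\le\frk(g)\cdot\dim B.
\]
In particular, if $Q_1,\dots,Q_t\in\F[\vecx]$ have zero constant terms, then $\frk(g(Q_1,\dots,Q_t))\le\frk(g)$.
\end{lemma}

\begin{proof}
Let $B'=B[\vecy]/(y_1^p,\dots,y_t^p)=B\otimes A_t$. In $B'$ we have $(y_j\pm b_j)^p=0$. So $y_j\mapsto y_j+b_j$ defines a $B$-algebra automorphism of $B'$, with inverse $y_j\mapsto y_j-b_j$. It maps the ideal $g(\vecy)B'$ onto $g(\vecy+\vecb)B'$. Therefore
\[
\dim\big(g(\vecy+\vecb)B'\big)=\dim\big(g(\vecy)B'\big)=\dim B\cdot p^t\cdot\frk(g).
\]
Write $B'=\bigoplus_uB\vecy^u$, and order the $p^t$ summands by the degree of $\vecy^u$. Every term of $g(\vecy+\vecb)-g(\vecb)$ has positive degree in $\vecy$. So multiplication by $g(\vecy+\vecb)$ is block triangular, and each diagonal block is multiplication by $g(\vecb)$ on $B$. Its rank is thus at least $p^t\cdot\dim(g(\vecb)B)$. This proves the first assertion. For the second, take $B=A_n$ and use \eqref{eq:frob}.
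\end{proof}

We now allow factors with arbitrary constant terms. The following lemma is needed only in Section~\ref{sec:circuits}.

\begin{lemma}[\textbf{Low-degree approximation of a product}]\label{lem:sqrt}
Let $P_1,\dots,P_t\in\F[\vecx]$. Let $a_1,\dots,a_t,\sigma\ge0$ be real numbers with $\deg P_j\le a_j$ and $\sum_ja_j^2\le\sigma^2$. For every $\lambda>0$ there is a polynomial $P$ with
\[
\deg P\le\lambda\sigma\qquad\text{and}\qquad\frk(P_1\cdots P_t-P)\le2\exp\left(-\lambda^2/(2p^2)\right).
\]
\end{lemma}

\begin{proof}
If all $a_j$ are zero, the product is a constant and we take it as $P$. Otherwise, write $P_j=c_j+Q_j$ with $c_j=P_j(\zero)$. Give the monomial $\vecy^u$ the weight $w(u)=\sum_ja_ju_j$, and split
\[
\prod_{j=1}^t(c_j+y_j)=g_0(\vecy)+g(\vecy),
\]
where $g_0$ collects the monomials of weight at most $\lambda\sigma$ and $g$ collects the rest. Put $P=g_0(Q_1,\dots,Q_t)$. Then $\deg P\le\lambda\sigma$, and $P_1\cdots P_t-P=g(Q_1,\dots,Q_t)$. By Lemma~\ref{lem:subst}, it remains to bound $\frk(g)$.

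We count as in \cite{CLP17,EG17}. Let $u$ be uniform in $\{0,\dots,p-1\}^t$, and let $\mu$ be the mean of $w(u)$. The space $gA_t$ is spanned by the elements $g\vecy^u$. Those with $w(u)\ge\mu-\lambda\sigma/2$ lie in the span of the basis monomials of weight greater than $\mu+\lambda\sigma/2$. Hence
\[
\frk(g)\le\Pr\big[w(u)<\mu-\lambda\sigma/2\big]+\Pr\big[w(u)>\mu+\lambda\sigma/2\big].
\]
The terms $a_ju_j$ are independent and lie in intervals of length at most $pa_j$. By Hoeffding's inequality, each of the two probabilities is at most
\[
\exp\left(-\frac{2(\lambda\sigma/2)^2}{p^2\sigma^2}\right)=\exp\left(-\frac{\lambda^2}{2p^2}\right).\qedhere
\]
\end{proof}

\section{Lower bound for homogeneous formulas}\label{sec:formulas}

\subsection{Decomposition of unit-free formulas}

\begin{lemma}[\textbf{Low degree plus small measure}]\label{lem:decomp}
Let $C$ be a unit-free formula of size $s$ and product-depth at most $\Delta$, where $\Delta\ge1$. For every real $r>0$ we can write $C=P+E$, where
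\[
P(\zero)=0,\qquad\deg P<r,\qquad\frk(E)\le s\cdot\theta^{\Delta(r^{1/\Delta}-1)}.
\]
\end{lemma}

\begin{proof}
We use induction on the number of gates, for all $\Delta$ and $r$ at once. If $r\le1$, the claimed bound is at least $1$, and we take $P=0$ and $E=C$. So let $r>1$. If $C$ is a variable, take $P=C$ and $E=0$.

Otherwise, let $C_1,\dots,C_t$ be the polynomials entering the output gate. They are scalar multiples of the outputs of subformulas of sizes $s_1,\dots,s_t$, where $\sum_js_j=s$. Multiplying by a scalar preserves the conclusion of the lemma, so the induction hypothesis applies to each $C_j$.

\medskip
\noindent\textbf{Case 1:} The output gate is a sum. Decompose each $C_j$ with the same $\Delta$ and $r$, and add the decompositions. The bound follows from Proposition~\ref{prop:basic}(1).

\medskip
\noindent\textbf{Case 2:} The output gate is a product and $\Delta=1$. Then the $C_j$ are linear forms. If $t<r$, take $P=C$ and $E=0$. If $t\ge r$, take $P=0$ and $E=C$. Lemma~\ref{lem:product} gives $\frk(E)\le\theta^t\le\theta^{r-1}$.

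\medskip
\noindent\textbf{Case 3:} The output gate is a product and $\Delta\ge2$. Decompose $C_j=P_j+E_j$ with the parameters $\Delta-1$ and $r/t$. Put $P=P_1\cdots P_t$. Then $P(\zero)=0$ and $\deg P<r$. Telescoping gives
\[
E:=C-P=\sum_{j=1}^tP_1\cdots P_{j-1}\cdot E_j\cdot C_{j+1}\cdots C_t.
\]
In the $j$-th summand, $E_j$ is multiplied by $t-1$ polynomials with zero constant terms. By Lemma~\ref{lem:product} and Proposition~\ref{prop:basic}(1),
\[
\frk(E)\le\theta^{t-1}\sum_{j=1}^t\frk(E_j)\le s\cdot\theta^{\,t+(\Delta-1)(r/t)^{1/(\Delta-1)}-\Delta}.
\]
Apply the AM--GM inequality to $t$ and $\Delta-1$ copies of $(r/t)^{1/(\Delta-1)}$. It gives
\[
t+(\Delta-1)(r/t)^{1/(\Delta-1)}\ge\Delta r^{1/\Delta}.
\]
Since $\theta<1$, the claimed bound follows.
\end{proof}

\subsection{High Frobenius rank implies lower bounds}

\begin{lemma}[\textbf{High Frobenius rank implies lower bounds}]\label{lem:criterion}
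Let $f$ be homogeneous of degree $d\ge1$, and let $\Delta\ge1$. Every homogeneous or unit-free formula of product-depth at most $\Delta$ computing $f$ has size at least
\[
\frk(f)\cdot\exp\big(\Delta(d^{1/\Delta}-1)/p\big).
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:normal}, we may assume that the formula is unit-free. Let $s$ be its size. Lemma~\ref{lem:decomp} with $r=d$ gives $f=P+E$ with $\deg P<d$. Then $\deg E=d$ and $H_d(E)=f$. By Proposition~\ref{prop:basic}(2),
\[
\frk(f)\le\frk(E)\le s\cdot\theta^{\Delta(d^{1/\Delta}-1)}\le s\cdot\exp\big(-\Delta(d^{1/\Delta}-1)/p\big).\qedhere
\]
\end{proof}

\subsection{The hard polynomials}

Let $W_{a,b}$ be the matrix whose rows are indexed by the $a$-subsets $S$ of $[n]$ and whose columns are indexed by the $b$-subsets $T$ of $[n]$. Its entry is $1$ if $S\subseteq T$ and $0$ otherwise. The following bound is one term of Wilson's formula for the rank of $W_{a,b}$ \cite{Wil90,Fra90}. Appendix~\ref{app:inclusion} contains a short proof. We use the convention $\binom n{-1}=0$.

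\begin{claim}\label{clm:inclusion}
If $0\le a\le b\le n-a$, then $\rank W_{a,b}\ge\binom na-\binom n{a-1}$ over every field.
\end{claim}

\begin{lemma}[\textbf{$\ESym$ and $\IMM$ as hard polynomials}]\label{lem:esym}
If $d\ge1$ and $n\ge d^2$, then
\[
\frk(\IMM_{n,d})\ge\frk(\ESym_{n,d})\ge\frac1{3d}.
\]
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:proj} and Lemma~\ref{lem:subst}. By the same lemma, setting variables to zero cannot increase the measure. So for the second inequality we may assume that $n=d^2$. Then $n-d$ is even.

Let $B=\F[\vecx]/(x_1^2,\dots,x_n^2)$. It has dimension $2^n$, and $x_i^p=0$ in $B$. Moreover, in $B$,
\[
\ESym_{n,d}\cdot x_S=\sum_{T\supseteq S,\ |T|=|S|+d}x_T.
\]
So multiplication by $\ESym_{n,d}$ maps the degree-$a$ part of $B$ to the degree-$(a+d)$ part, with matrix $W_{a,a+d}$. Claim~\ref{clm:inclusion} applies for $a\le(n-d)/2$. Together with Lemma~\ref{lem:subst}, it gives
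\[
\frk(\ESym_{n,d})\ge2^{-n}\sum_{a=0}^{(n-d)/2}\left(\binom na-\binom n{a-1}\right)=2^{-n}\binom n{(n-d)/2}.
\]
For $d=1$ this equals $1/2$. For $d\ge2$, put $\alpha=(1-1/d)/2$, and let $\mathrm{h}$ denote the binary entropy function. We use the standard estimates $\binom n{\alpha n}\ge2^{n\mathrm{h}(\alpha)}/\sqrt{8n\alpha(1-\alpha)}$ \cite[Chapter 10]{MS77} and $\mathrm{h}(\alpha)\ge4\alpha(1-\alpha)$. Here $4\alpha(1-\alpha)=1-1/n$, so
\[
2^{-n}\binom n{\alpha n}\ge\frac1{2\sqrt{2n}}\ge\frac1{3d}.\qedhere
\]
\end{proof}

For the read-once polynomials, we need to know that a sum can recover what a product loses. The next claim is proved in Appendix~\ref{app:sum}.

\begin{claim}\label{clm:sum}
Let $g_1,\dots,g_K$ have zero constant terms and use pairwise disjoint sets of variables. Then
\[
\frk(g_1+\dots+g_K)\ge\frac12\Big(1-\prod_{i=1}^K\big(1-\frk(g_i)\big)\Big).
\]
\end{claim}

\begin{lemma}[\textbf{$R_{k,h}$ as a hard polynomial}]\label{lem:readonce}
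For all $k\ge2$ and $h\ge0$, we have $\frk(R_{k,h})\ge1/3$.
\end{lemma}

\begin{proof}
We use induction on $h$. A variable has measure $\theta\ge1/2$. For $h\ge1$, each of the $K=2\cdot3^k$ products in the definition of $R_{k,h}$ has measure at least $3^{-k}$, because its factors use disjoint sets of variables. By Claim~\ref{clm:sum},
\[
\frk(R_{k,h})\ge\tfrac12\big(1-(1-3^{-k})^K\big)\ge\tfrac12(1-e^{-2})>\tfrac13.\qedhere
\]
\end{proof}

\subsection{Putting everything together: the formula lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Lemmas~\ref{lem:criterion} and~\ref{lem:esym}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
By Lemmas~\ref{lem:criterion} and~\ref{lem:readonce}, a homogeneous formula of product-depth at most $\Delta$ for $R_{k,h}$ has size at least
\begin{equation}\label{eq:ro}
\tfrac13\exp\big(\Delta(k^{h/\Delta}-1)/p\big).
\end{equation}

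\noindent\textbf{Item 1.} Here $k=2$ and $K=18$. Since $\Delta\le h$, we have $d^{1/\Delta}\ge2$, and so $d^{1/\Delta}-1\ge d^{1/\Delta}/2$. The lower bound follows from \eqref{eq:ro}.

For the upper bound, let $M_\ell$ be the number of monomials of $R_{2,\ell}$. Then $M_0=1$ and $M_\ell=18M_{\ell-1}^2$, so $M_\ell=18^{2^\ell-1}$. Writing $R_{2,\ell}$ as a sum of monomials gives a homogeneous formula of product-depth $1$ with $2^\ell M_\ell\le36^{2^\ell}$ leaves. Replacing the variables of $R_{2,\ell}$ by disjoint copies of $R_{2,\ell'}$ yields $R_{2,\ell+\ell'}$. Now write $h=\ell_1+\dots+\ell_\Delta$ with $1\le\ell_i\le\lceil h/\Delta\rceil$, and compose the $\Delta$ corresponding formulas. The result is homogeneous and has product-depth $\Delta$. Its size is at most $\prod_i36^{2^{\ell_i}}\le36^{2\Delta d^{1/\Delta}}$.

\medskip
\noindent\textbf{Item 2.} The defining formula has size $N=(2k\cdot3^k)^{2\Delta}$, so $\ln N\le2k\Delta\ln6\le3.6\,k\Delta$. For $h=2\Delta$, the exponent in \eqref{eq:ro} is
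\[
\frac{\Delta(k^2-1)}p\ge\frac{3\Delta k^2}{4p}\ge\frac{k\ln N}{5p}.\qedhere
\]
\end{proof}

\section{Lower bound for circuits of subquadratic formal degree}\label{sec:circuits}

In this section, input gates may be labelled by constants and gates may be shared.

\subsection{Decomposition of circuits}

\begin{lemma}[\textbf{Low-degree approximation of a circuit}]\label{lem:approx}
Let $C$ be a circuit with $s$ product gates, product-depth at most $\Delta$ and formal degree at most $D$. For every $\lambda\ge1$ there is a polynomial $P$ with
\[
\deg P\le\lambda^\Delta\sqrt D\qquad\text{and}\qquad\frk(C-P)\le2s\cdot\exp\left(-\lambda^2/(2p^2)\right).
\]
\end{lemma}

\begin{proof}
For a gate $v$, let $C_v$ be its polynomial, $D(v)$ its formal degree, and $\delta(v)$ the product-depth of the subcircuit rooted at $v$. Going through the gates in topological order, we define polynomials $P_v$ such that
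\begin{equation}\label{eq:inv}
\deg P_v\le\lambda^{\delta(v)}\sqrt{D(v)}.
\end{equation}
At an input gate, put $P_v=C_v$. Otherwise, let the wires entering $v$ come from $v_1,\dots,v_t$ and carry the constants $c_1,\dots,c_t$.

If $v$ is a sum gate, put $P_v=\sum_jc_jP_{v_j}$. Then \eqref{eq:inv} holds because $\delta(v_j)\le\delta(v)$, $D(v_j)\le D(v)$ and $\lambda\ge1$.

If $v$ is a product gate, then $\delta(v_j)\le\delta(v)-1$ and $\sum_jD(v_j)=D(v)$. Apply Lemma~\ref{lem:sqrt} to the polynomials $c_jP_{v_j}$, with
\[
a_j=\lambda^{\delta(v)-1}\sqrt{D(v_j)}\qquad\text{and}\qquad\sigma=\lambda^{\delta(v)-1}\sqrt{D(v)}.
\]
It gives a polynomial $P_v$ satisfying \eqref{eq:inv} such that $E_v:=\prod_j(c_jP_{v_j})-P_v$ has measure at most $2\exp(-\lambda^2/(2p^2))$.

Let $I\subseteq\F[\vecx]$ be the ideal generated by the $s$ polynomials $E_v$. Modulo $I$, the $P_v$ obey the same recurrences as the $C_v$, and they agree at the input gates. Hence $C_v-P_v\in I$ for every $v$. Take $P=P_v$ for the output gate $v$, and apply Proposition~\ref{prop:basic}(1).
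\end{proof}

\subsection{Putting everything together: the circuit lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
Put $k=\min\{d,\lfloor\sqrt{n/2}\rfloor\}\ge1$. Then $m/8\le k^2\le m$. So it suffices to show that the size is at least
\begin{equation}\label{eq:goal}
\frac1{6pk^3}\cdot\exp\left(\frac{(k^2/D)^{1/\Delta}}{2p^2}\right).
\end{equation}
If $D\ge k^2$, this quantity is less than $1$. So assume that $D<k^2$, and let $s$ be the number of product gates. Substituting linear forms or constants for variables does not increase $s$, the product-depth or the formal degree. By \eqref{eq:proj}, we may therefore assume that the circuit computes $\ESym_{n,d}$.

Keep $k^2$ of the variables, set $d-k$ others to $1$, and set the rest to $0$. This is possible because $k^2\le n/2$ and $d\le n/2$. The circuit now computes
\[
g=\sum_{j=k}^d\binom{d-k}{d-j}\ESym_{k^2,j},\qquad\text{and so}\qquad H_k(g)=\ESym_{k^2,k}.
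\]
Take any $\lambda$ with $1\le\lambda<(k^2/D)^{1/(2\Delta)}$. Lemma~\ref{lem:approx} gives a polynomial $P$ in the $k^2$ remaining variables, of degree less than $k$. Thus $H_k(g-P)=\ESym_{k^2,k}$. By Lemma~\ref{lem:esym} and Proposition~\ref{prop:basic}(3),
\[
\frac1{3k}\le\frk(\ESym_{k^2,k})\le pk^2\cdot\frk(g-P)\le2pk^2s\cdot\exp\left(-\lambda^2/(2p^2)\right).
\]
Letting $\lambda$ tend to $(k^2/D)^{1/(2\Delta)}$ shows that $s$ is at least \eqref{eq:goal}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

In characteristic $p$, every non-constant homogeneous polynomial is nilpotent of order at most $p$ in the algebra $A_n$. This fact gives lower bounds for homogeneous formulas with the optimal dependence on the depth, at all depths below logarithmic. It cannot give superpolynomial bounds at logarithmic depth, since $R_{2,h}$ has a homogeneous formula of polynomial size and measure at least $1/3$. To go further, one would like each factor to lose more than a constant fraction.

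\medskip
\noindent\textbf{Problem 1.} Show that $\ESym_{d^2,d}$ has no homogeneous formulas of size $\poly(d)$ over some infinite field.

\medskip
In characteristic zero, $\ESym_{n,d}$ is congruent to $(x_1+\dots+x_n)^d/d!$ modulo the squares of the variables. So the quotient used in Lemma~\ref{lem:esym} cannot distinguish it from a single product of linear forms.

\medskip
\noindent\textbf{Problem 2.} Prove an analogue of Theorem~\ref{thm:main} in characteristic zero. In positive characteristic, prove a lower bound of $\exp(d^{\Omega(1/\Delta)})$ for $\IMM_{d^2,d}$ with no restriction on the formal degree.

\medskip
Lemma~\ref{lem:criterion} turns estimates on Hilbert--Kunz functions into formula lower bounds. Closely related invariants of the determinant are studied in \cite{HMPT26}.

\medskip
\noindent\textbf{Problem 3.} Is $\frk(\det_n)\ge n^{-O(1)}$? If so, the determinant needs homogeneous formulas of superpolynomial size at every depth $o(\log n)$.

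\begin{thebibliography}{AGKST22}

\bibitem[ABT26]{ABT26} J.~Armand, A.~R.~Behera, and S.~Tavenas. Lower bounds for depth-5 algebraic circuits with bounded fan-in of top product gates. ECCC TR26-104, 2026.

\bibitem[AGKST22]{AGKST} P.~Amireddy, A.~Garg, N.~Kayal, C.~Saha, and B.~Thankey. Low-depth arithmetic circuit lower bounds via shifted partials. arXiv preprint, November 2022.

\bibitem[BDS22]{BDS22} C.~S.~Bhargav, S.~Dutta, and N.~Saxena. Improved lower bound, and proof barrier, for constant depth algebraic circuits. In \emph{MFCS}, 2022.

\bibitem[BST13]{BST13} M.~Blickle, K.~Schwede, and K.~Tucker. $F$-signature of pairs: continuity, $p$-fractals and minimal log discrepancies. \emph{J. London Math. Soc.}, 87, 2013.

\bibitem[CLP17]{CLP17} E.~Croot, V.~F.~Lev, and P.~P.~Pach. Progression-free sets in $\mathbb{Z}_4^n$ are exponentially small. \emph{Ann. of Math.}, 185, 2017.

\bibitem[CLS19]{CLS19} S.~Chillara, N.~Limaye, and S.~Srinivasan. Small-depth multilinear formula lower bounds for iterated matrix multiplication with applications. \emph{SIAM J. Comput.}, 48(1), 2019.

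\bibitem[EG17]{EG17} J.~S.~Ellenberg and D.~Gijswijt. On large subsets of $\F_q^n$ with no three-term arithmetic progression. \emph{Ann. of Math.}, 185, 2017.

\bibitem[FLMST23]{FLMST} H.~Fournier, N.~Limaye, G.~Malod, S.~Srinivasan, and S.~Tavenas. Towards optimal depth-reductions for algebraic formulas. In \emph{CCC}, 2023. arXiv:2302.06984.

\bibitem[FLST24]{FLST24} H.~Fournier, N.~Limaye, S.~Srinivasan, and S.~Tavenas. On the power of homogeneous algebraic formulas. In \emph{STOC}, 2024. ECCC TR23-191.

\bibitem[For24]{For24} M.~A.~Forbes. Low-depth algebraic circuit lower bounds over any field. In \emph{CCC}, 2024.

\bibitem[Fra90]{Fra90} P.~Frankl. Intersection theorems and mod $p$ rank of inclusion matrices. \emph{J. Combin. Theory Ser. A}, 54, 1990.

\bibitem[HM93]{HM93} C.~Han and P.~Monsky. Some surprising Hilbert--Kunz functions. \emph{Math. Z.}, 214, 1993.

\bibitem[HMPT26]{HMPT26} H.~Huang, C.~Meng, S.~Pande, and Y.~Tarasova. The $F$-signature of determinantal rings. arXiv:2609.32955, 2026.

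\bibitem[HR03]{HR03} G.~Heged\H{u}s and L.~R\'onyai. Gr\"obner bases for complete uniform families. \emph{J. Algebraic Combin.}, 17, 2003.

\bibitem[HY11]{HY11} P.~Hrube\v{s} and A.~Yehudayoff. Homogeneous formulas and symmetric polynomials. \emph{Comput. Complexity}, 20(3), 2011.

\bibitem[KLSS17]{KLSS17} N.~Kayal, N.~Limaye, C.~Saha, and S.~Srinivasan. An exponential lower bound for homogeneous depth four arithmetic formulas. \emph{SIAM J. Comput.}, 46(1), 2017.

\bibitem[KS17]{KS17} M.~Kumar and S.~Saraf. On the power of homogeneous depth 4 arithmetic circuits. \emph{SIAM J. Comput.}, 46(1), 2017.

\bibitem[KS19]{KS19} M.~Kumar and R.~Saptharishi. The computational power of depth five arithmetic circuits. \emph{SIAM J. Comput.}, 48(1), 2019.

\bibitem[LST21]{LST21} N.~Limaye, S.~Srinivasan, and S.~Tavenas. Superpolynomial lower bounds against low-depth algebraic circuits. In \emph{FOCS}, 2021.

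\bibitem[LST22]{LST22} N.~Limaye, S.~Srinivasan, and S.~Tavenas. On the partial derivative method applied to lopsided set-multilinear polynomials. In \emph{CCC}, 2022.

\bibitem[Mon83]{Mon83} P.~Monsky. The Hilbert--Kunz function. \emph{Math. Ann.}, 263, 1983.

\bibitem[MS77]{MS77} F.~J.~MacWilliams and N.~J.~A.~Sloane. \emph{The Theory of Error-Correcting Codes}. North-Holland, 1977.

\bibitem[NW97]{NW97} N.~Nisan and A.~Wigderson. Lower bounds on arithmetic circuits via partial derivatives. \emph{Comput. Complexity}, 6(3), 1997.

\bibitem[Ope26]{OAI26} OpenAI. Homogeneous depth-five lower bounds for iterated matrix multiplication. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[Raz87]{Raz87} A.~A.~Razborov. Lower bounds on the size of bounded depth circuits over a complete basis with logical addition. \emph{Math. Notes}, 41, 1987.

\bibitem[RS19]{RS19} B.~Rossman and S.~Srinivasan. Separation of $\mathrm{AC}^0[\oplus]$ formulas and circuits. \emph{Theory Comput.}, 15, 2019.

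\bibitem[RY09]{RY09} R.~Raz and A.~Yehudayoff. Lower bounds and separations for constant depth multilinear circuits. \emph{Comput. Complexity}, 18(2), 2009.

\bibitem[Smo87]{Smo87} R.~Smolensky. Algebraic methods in the theory of lower bounds for Boolean circuit complexity. In \emph{STOC}, 1987.

\bibitem[SW01]{SW01} A.~Shpilka and A.~Wigderson. Depth-3 arithmetic circuits over fields of characteristic zero. \emph{Comput. Complexity}, 10(1), 2001.

\bibitem[Wil90]{Wil90} R.~M.~Wilson. A diagonal form for the incidence matrices of $t$-subsets vs.\ $k$-subsets. \emph{European J. Combin.}, 11, 1990.

\end{thebibliography}

\appendix

\section{Proofs from Section~\ref{sec:prelim}}\label{app:prelim}

\subsection{Proof of Proposition~\ref{prop:basic}}

\begin{enumerate}
\item We have $fA_n\subseteq\sum_ig_iA_n$.

\item Choose monomials $u_1,\dots,u_r$ such that the elements $H_d(f)u_i$ form a basis of $H_d(f)A_n$. Suppose that $\sum_ic_ifu_i=0$ in $A_n$, with some $c_i\ne0$. Let $e$ be the largest degree of a monomial $u_i$ with $c_i\neq0$. The component of degree $d+e$ of this relation is $\sum_{i:\deg u_i=e}c_iH_d(f)u_i=0$, which contradicts the choice of the $u_i$. So the elements $fu_i$ are linearly independent, and $\dim(fA_n)\ge r$.

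\item The algebra $A_n$ has $(p-1)n+1\le pn$ graded parts. For each $e$, consider multiplication by $H_k(f)$ from the part of degree $e$ to the part of degree $e+k$. In the monomial basis, its matrix is a submatrix of the matrix of multiplication by $f$. So its rank is at most $\dim(fA_n)$. Now sum over $e$.\qed
\end{enumerate}

\subsection{Proof of Proposition~\ref{prop:normal}}

We modify each non-input gate $v$ that computes a non-constant polynomial, say of degree $e$. If $v$ is a sum gate, delete the wires from all children that do not compute a polynomial of degree exactly $e$. Comparing components of degree $e$ shows that the value of $v$ is unchanged. If $v$ is a product gate, delete the wires from all children that compute constants, and multiply the label of one remaining wire by their contribution.

Now discard the gates that have no path to the output. Every remaining gate computes a non-constant polynomial, so all remaining input gates are variables. By induction, the formal degree of each remaining gate equals its degree. No gates or wires were added.\qed

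\section{Proofs from Section~\ref{sec:formulas}}

\subsection{Proof of Claim~\ref{clm:inclusion}}\label{app:inclusion}

We use ballot sets, as in \cite{Fra90,HR03}. Call $S\subseteq[n]$ a \emph{ballot set} if $|S\cap[j]|\le j/2$ for all $j\in[n]$. Every subset of a ballot set is a ballot set. For $a\le n/2$, the reflection principle shows that there are exactly $\binom na-\binom n{a-1}$ ballot sets of size $a$.

Let $V(n,\ell)$ be the span of the monomials $x_S$, where $S\subseteq[n]$ is a ballot set of size at most $\ell$. Let $L(n,b)$ be the set of points of $\{0,1\}^n$ with exactly $b$ ones. We prove the following statement by induction on $n$.
\begin{center}
\emph{For $0\le b\le n$, no non-zero $g\in V(n,\min\{b,n-b\})$ vanishes on $L(n,b)$.}
\end{center}
The substitution $x_i\mapsto1-x_i$, applied to all $i$, is an involution. It preserves each space $V(n,\ell)$ and exchanges $L(n,b)$ with $L(n,n-b)$. So we may assume that $b\le n/2$. If $b=0$, then $g$ is a constant and the statement is clear. This covers $n\le1$.

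Let $1\le b\le n/2$, and suppose that $g=g_0+x_ng_1$ vanishes on $L(n,b)$, where $g_0$ and $g_1$ do not involve $x_n$. A ballot subset of $[n-1]$ has size at most $\lfloor(n-1)/2\rfloor\le n-1-b$. Hence $g_0\in V(n-1,\min\{b,n-1-b\})$. Setting $x_n=0$ shows that $g_0$ vanishes on $L(n-1,b)$, so $g_0=0$ by induction. Setting $x_n=1$ then shows that $g_1\in V(n-1,b-1)$ vanishes on $L(n-1,b-1)$. Since $b-1\le n-b$, induction gives $g_1=0$. This proves the statement.

Finally, the row of $W_{a,b}$ indexed by $S$ lists the values of $x_S$ on $L(n,b)$. Since $a\le\min\{b,n-b\}$, the rows indexed by the ballot sets of size $a$ are linearly independent.\qed

\subsection{Proof of Claim~\ref{clm:sum}}\label{app:sum}

Let $V_i$ be the algebra of polynomials in the variables of $g_i$, modulo the $p$-th powers of these variables. Let $T_i$ be multiplication by $g_i$ on $V_i$. It is nilpotent, so it has a Jordan form over $\F$. Write $V_i=Z_i\oplus U_i$, where $Z_i$ is the sum of the Jordan blocks of size $1$ and $U_i$ is the sum of the other blocks. A nilpotent block of size $\ell$ has rank $\ell-1$, so
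\begin{equation}\label{eq:jordan}
\tfrac12\dim U_i\le\rank(T_i|_{U_i})=\rank T_i\le\dim U_i.
\end{equation}
Let $T$ be multiplication by $g_1+\dots+g_K$ on $V=V_1\otimes\dots\otimes V_K$. The space $V$ is the direct sum of the $T$-invariant subspaces $Z=Z_1\otimes\dots\otimes Z_K$ and
\[
Y_i=Z_1\otimes\dots\otimes Z_{i-1}\otimes U_i\otimes V_{i+1}\otimes\dots\otimes V_K\qquad(i\in[K]).
\]
After reordering the tensor factors, $T$ acts on $Y_i$ as $T_i|_{U_i}\otimes I+I\otimes T'$. Here $T'$ is a sum of commuting nilpotent operators, so it is strictly triangular in some basis. In that basis, $T|_{Y_i}$ is block triangular, with every diagonal block equal to $T_i|_{U_i}$. By \eqref{eq:jordan}, its rank is at least $\frac12\dim Y_i$. Summing over $i$ gives $\rank T\ge\frac12(\dim V-\dim Z)$. Finally, \eqref{eq:jordan} also gives $\dim Z_i\le(1-\frk(g_i))\dim V_i$, so $\dim Z\le\dim V\cdot\prod_i(1-\frk(g_i))$.\qed

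\end{document}
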